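\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}{Fact}
\numberwithin{equation}{section}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\E}{\mathbf{E}}

\begin{document}

\title{Fibering of random groups (and the Marchenko--Pastur law)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We first compute the covariance of a long random cyclically reduced word,
viewed as a flow on the Cayley tree, and find a multiple of an orthogonal
projection. Together with a count of circuits, this shows that the
second boundary operator of a random group with $n$ generators and $m$
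relators obeys the Marchenko--Pastur law with parameter $m/(n-1)$. We
deduce the $\ell^2$-Betti numbers of such a group for all $m$ and $n$.
It follows that, with probability tending to one, the group virtually
fibers exactly when $m\ge n-1$, and is coherent exactly when $m\le n-1$.
We then pass to Gromov's model, and show that random groups at any
density $0<d<1/6$ virtually fiber and are incoherent.
\end{abstract}

\maketitle

\section*{Introduction}

This paper concerns the group
$G=\langle x_1,\dots,x_n\mid r_1,\dots,r_m\rangle$, where $n\ge2$ and the
relators are long random cyclically reduced words. We prove that, with
probability tending to one as the length grows,
\[
b_1^{(2)}(G)=\max(n-1-m,0),\qquad b_2^{(2)}(G)=\max(m-n+1,0).
\]
This decides when $G$ is \emph{coherent} (every finitely generated subgroup
is finitely presented), and when it \emph{virtually fibers} (some subgroup
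of finite index maps onto $\Z$ with finitely generated kernel).

Coherence for $m=1$, $n\ge3$ is due to Sapir and \v Spakulov\'a \cite{SS}.
Kielak, Kropholler and Wilkes \cite{KKW} computed the $\ell^2$-Betti
numbers and proved coherence whenever $m\le n-2$. For $m=n-1$ they showed
that $G$ is free-by-cyclic with positive probability, extending the
two-generator result of Dunfield and Thurston \cite{DT}. Their work leaves
open what happens with probability tending to one when $m=n-1$, and what
happens when $m\ge n$, where incoherence is expected (see Wise's survey
\cite{Wsurvey}). The case $n=2$ follows quickly from known results (Remark
\ref{two}). For $n\ge3$ I know of no earlier solution of either problem.
The arguments of \cite{DT,KKW,SS} use a homomorphism from $G$ onto $\Z$,
and a random group with $m\ge n$ has none.

Our starting point is an idea of Rivin \cite{Rivin}. He treats cyclically
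reduced words as circuits in a graph, and reads their statistics off a
transfer matrix. In particular, he finds that the variance of a function
summed along long paths without backtracking vanishes just for gradients.
We apply this to the chain traced by a relator in the Cayley graph. The
covariance is now an operator, whose kernel again consists of gradients.
The complement of the gradients has von Neumann dimension $n-1$, and the $m$
relators behave like $m$ independent random vectors in a space of that
dimension.

The paper runs as follows. In Section \ref{model} we set up the transfer
matrix and count subwords of a random relator. Section \ref{cov} converts
these counts into the covariance operator (Theorem \ref{covthm}). The
results we quote from group theory are collected in Section \ref{facts}.
In Section \ref{circ} we show that short circuits of $2$-cells are arranged
along trees, and count them (Theorem \ref{count}). The limiting
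distribution of the spectrum follows in Section \ref{limit} (Theorem
\ref{MP}).

In Section \ref{appl} we use the limiting distribution to locate the
$\ell^2$-Betti numbers with an error smaller than one. They are known to be
integers, so this determines them (Theorem \ref{betti}). Fibering and
coherence are settled in Theorem \ref{main}. Finally, in Section \ref{dens}
we allow exponentially many relators (Theorem \ref{density}).

\section{A model and a transfer matrix}\label{model}

Let $F$ be the free group on $x_1,\dots,x_n$, with $n\ge2$, and put
$q=2n-1$. The relators $r_1,\dots,r_m$ are independent, and $r_i$ is uniform
among the cyclically reduced words of length $\ell_i$. Until Section
\ref{dens}, the number $m\ge1$ is fixed, $\ell_i\le\ell$, and
$\ell_i/\ell\to1$ as $\ell\to\infty$. This includes relators of length
exactly $\ell$. By conditioning on the lengths, it also covers relators
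chosen uniformly among the cyclically reduced words of length at most
$\ell$. We write \emph{a.a.s.} for ``with probability tending to $1$ as
$\ell\to\infty$''. In this section and the next, implied constants depend
only on $n$.

Following \cite{Rivin}, let $A$ be the matrix indexed by the $2n$ letters,
with $A_{xy}=0$ if $y=x^{-1}$ and $A_{xy}=1$ otherwise. Cyclically reduced
words are the closed walks of $A$. The matrix $A$ multiplies constant
vectors by $q$, and acts on their orthogonal complement as minus the
permutation $x\mapsto x^{-1}$. Hence
\begin{equation}\label{power}
(A^s)_{xy}=\frac{q^s}{2n}+O(1),\qquad \tr A^\ell=q^\ell+O(1).
\end{equation}

\subsection{Counting subwords}
Let $r$ be a uniform cyclically reduced word of length $\ell$, read
cyclically. Put $p_j=1/(2nq^j)$, so that $1/p_j$ is the number of reduced
words of length $j+1$. A given such word, with first letter $x$ and last
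letter $y$, occurs at a given position of $r$ with probability
\begin{equation}\label{one}
(A^{\ell-j})_{yx}/\tr A^\ell=p_j\bigl(1+O(q^{j-\ell})\bigr).
\end{equation}
Now take two given words of length $j+1$ and two disjoint positions for
them, separated by $s\ge1$ steps on one side and $s'\ge1$ on the other, so
that $s+s'+2j=\ell$. By \eqref{power}, both words occur with probability
\begin{equation}\label{twoocc}
p_j^2\bigl(1+O(q^{-s}+q^{-s'})\bigr).
\end{equation}

Let $N_r(w)$ be the number of occurrences of a word $w$ of length $j+1$ in
$r$, and suppose $j<\ell/4$. Two overlapping occurrences at offset $t$
prescribe a word of length $j+t+1$, and so have probability $O(p_{j+t})$.
Summing over pairs of positions gives
$\E N_r(w)^2\le\ell^2p_j^2+O(\ell p_j)$. With \eqref{one}, this yields
$\E(N_r(w)-\ell p_j)^2=O(\ell p_j)$. Summing over $w$, we have proved:

\begin{lemma}\label{var}
For $j<\ell/4$,
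\[
\E\sum_{|w|=j+1}\Bigl(\frac{N_r(w)}{\ell}-p_j\Bigr)^2=O(1/\ell).
\]
\end{lemma}

Say that a word \emph{occurs twice} if it can be read in the cyclic words
$r_1,\dots,r_m$ in two ways which differ in the relator, the starting
position or the direction.

\begin{lemma}\label{pieces}
If $2(L+1)\le\min\ell_i$, the probability that some word of length $L+1$
occurs twice is $O(m^2\ell^2q^{-L})$.
\end{lemma}

\begin{proof}
Fix the two readings. If they are disjoint, they agree with probability
$O(q^{-L})$, by \eqref{one} and \eqref{twoocc}. If they overlap and have
opposite directions, agreement would make the overlap equal to its own
inverse, which is impossible. If they overlap in the same direction at
offset $t$, agreement means that their union is one of $O(q^t)$ periodic
words, each of probability $O(q^{-L-t})$.
\end{proof}

\section{The covariance of a relator}\label{cov}

Let $T$ be the Cayley tree of $F$, with edges oriented by the generators,
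and let $f_a$ be the edge from $1$ to $x_a$. For an $F$-invariant operator
$K$ on $\ell^2(\text{edges of }T)$, put
\[
\Tr K=\sum_{a=1}^nK(f_a,f_a),\qquad
\|K\|_2^2=\sum_{a=1}^n\sum_f|K(f_a,f)|^2 .
\]
For edges $e,f$, let $d(e,f)$ be the distance between their midpoints. Let
$w(e,f)$ be the word of length $d(e,f)+1$ read along the geodesic which
begins with $e$ and ends with $f$. Put $\epsilon(e,f)=1$ if the first and
last letters of this word have the same sign, and $\epsilon(e,f)=-1$
otherwise. When $e=f$ we take $w(e,e)$ to be the label of $e$.

\begin{definition}
For a cyclically reduced word $r$ and $R<|r|/2$, let
\[
B_r^R(e,f)=\epsilon(e,f)\bigl(N_r(w(e,f))+N_r(w(e,f)^{-1})\bigr)
\quad\text{if }d(e,f)\le R,
\]
and let $B_r^R(e,f)=0$ otherwise.
\end{definition}

So $B_r^R(e,f)$ counts, with signs, the ways to lay $r$ along $T$ so that it
passes through $e$ and $f$. Lemma \ref{var} suggests comparing
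$B^R_r/\ell$ with the kernel $2p_{d(e,f)}\epsilon(e,f)$. This kernel is
$P/(n-1)$, where
\[
P(e,f)=\frac{n-1}{n}\,\epsilon(e,f)\,q^{-d(e,f)} .
\]
The next lemma is a standard computation with electrical currents (see
\cite{LP}). It is the counterpart, on the tree, of Rivin's statement about
gradients.

\begin{lemma}\label{proj}
$P$ is the orthogonal projection onto the space of square-summable flows
with zero divergence, and $\Tr P=n-1$.
\end{lemma}

\begin{proof}
Let $e$ run from $u$ to $v$. There are $2q^j$ edges at distance $j\ge1$ from
$e$, so $P(e,\cdot)$ is square-summable. This flow passes through $e$ and
divides equally among the $q$ further edges at each vertex, so it has zero
divergence. Define $h(y)=\pm q^{-d(y,\{u,v\})}/2n$, with the plus sign on
the side of $v$. Then $h$ is square-summable. Its gradient is $1/n$ on $e$,
and is $-\epsilon(e,f)(q-1)q^{-d(e,f)}/2n=-P(e,f)$ on every other edge $f$.
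Thus $\mathbf 1_e=P(e,\cdot)+\nabla h$, and $\nabla h$ is orthogonal to
every square-summable flow with zero divergence. The trace is read off the
diagonal.
\end{proof}

\begin{theorem}\label{covthm}
Let $r$ be a uniform cyclically reduced word of length $\ell$, and let
$R\to\infty$ with $R=O(\log\ell)$. Then
\[
\Bigl\|\frac1\ell B_r^R-\frac{P}{n-1}\Bigr\|\longrightarrow0
\]
in probability, where the norm is the operator norm.
\end{theorem}

\begin{proof}
Haagerup's inequality \cite[Lemma 1.4]{Haa} states that convolution by a
function supported on the words of length $j$ in $F$ has norm at most $j+1$
times the $\ell^2$ norm of the function. An invariant operator $K$ is an
$n\times n$ matrix of convolutions. If $K(e,f)=0$ for $d(e,f)>R$, these are
supported on words of length at most $R+1$, and so
\begin{equation}\label{haag}
\|K\|\le(R+2)^{3/2}\|K\|_2 .
\end{equation}
Let $P^R$ be the part of $P$ at distances at most $R$, and put
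$D=B_r^R/\ell-P^R/(n-1)$. Lemma \ref{var} gives $\E\|D\|_2^2=O(R/\ell)$.
Hence $\E\|D\|^2=O(R^4/\ell)\to0$. The part of $P$ at distance exactly $j$
has $\|\cdot\|_2$-norm $O(q^{-j/2})$, so \eqref{haag} also gives
$\|P-P^R\|\to0$.
\end{proof}

\section{Some facts about small cancellation and $\ell^2$-homology}
\label{facts}

Let $X$ be the presentation complex of $G$ and $\widetilde X$ its universal
cover. By a \emph{cell} we mean a closed $2$-cell of $\widetilde X$. The
first fact is classical $C'(1/6)$ theory; see \cite[Chapter V]{LS} and
\cite{Wcube}.

\begin{fact}\label{sc}
Suppose that $L\ge1$, that no word of length $L+1$ occurs twice, and that
all $\ell_i>6L$. Then $G$ is infinite, torsion-free and hyperbolic, and $X$
is aspherical. Cells are embedded discs. Two distinct cells are disjoint or
meet in one arc, possibly a vertex, with at most $L$ edges. Every nontrivial
cyclically reduced loop in the Cayley graph contains a subpath which is more
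than half of the boundary of a cell (Greendlinger's lemma).
\end{fact}

\begin{fact}\label{special}
A group as in Fact \ref{sc} acts properly and cocompactly on a CAT(0) cube
complex (Wise \cite{Wcube}). A hyperbolic group with such an action is
virtually compact special (Agol \cite{Agol}).
\end{fact}

\begin{fact}[Schreve \cite{Sch}]\label{atiyah}
Virtually compact special groups satisfy the strong Atiyah conjecture. In
particular, if such a group is torsion-free and has a finite classifying
space, its $\ell^2$-Betti numbers are integers.
\end{fact}

\begin{fact}[Kielak \cite{Kie}]\label{kielak}
An infinite, finitely generated, virtually RFRS group virtually fibers if
and only if its first $\ell^2$-Betti number vanishes. Virtually special
groups are virtually RFRS \cite{AgolF}.
\end{fact}

For a cell $\sigma$, let $z_\sigma$ be its boundary, a function on the edges
of $\widetilde X$. We study the operator
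\[
B=\partial_2\partial_2^*,\qquad B(e,f)=\sum_\sigma z_\sigma(e)z_\sigma(f),
\]
on $\ell^2(\text{edges of }\widetilde X)$. The edges $f_a$ and the trace
$\Tr$ are defined as on the tree. Let $\nu$ be the spectral measure of
$B/\ell$ with respect to $\Tr$. It has total mass $n$, and
$\rho=n-\nu(\{0\})$ is the von Neumann dimension of the closure of the image
of $\partial_2$. When $G$ is infinite and $X$ is aspherical, the kernel of
$\partial_1$ has dimension $n-1$, and therefore (see \cite{Luck})
\begin{equation}\label{rank}
b_1^{(2)}(G)=n-1-\rho,\qquad b_2^{(2)}(G)=m-\rho .
\end{equation}
In particular $\rho\le\min(m,n-1)$. Our task is to prove equality.

\section{Counting circuits of cells}\label{circ}

There is no probability in this section. Fix $k\ge1$, and assume that
\begin{equation}\label{hyp}
\ell/2\le\ell_i\le\ell,\qquad \ell\ge100k^2L,\qquad
\text{no word of length $L+1$ occurs twice,}
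\end{equation}
where $L\ge1$. Put $R=2kL$. Implied constants may now depend on $k$, $m$ and
$n$. Fact \ref{sc} applies, and shows that the Cayley graph has girth
greater than $\ell/4$.

A \emph{circuit} of length $s$ is a sequence
$(e_0,\sigma_1,e_1,\dots,\sigma_s,e_s)$ of edges and cells, with $e_s=e_0$
and $e_{j-1},e_j\subset\sigma_j$. Its sign is
$\prod_jz_{\sigma_j}(e_{j-1})z_{\sigma_j}(e_j)$. Then $\Tr B^k$ is the sum
of the signs of the circuits of length $k$, taken modulo the action of $G$.

A \emph{place} is a position in one of the cyclic words $r_i$. An edge of a
cell determines a place, and two pairs (cell, edge) with the same place
differ by a unique element of $G$. Two places are \emph{close} if they lie
in the same relator, at cyclic distance at most $R$. A \emph{list} is a
sequence of places $\mathbf u=(u_1,\dots,u_{2s})$ in which $u_{2j-1}$ and
$u_{2j}$ lie in the same relator, for each $j$. Modulo $G$, a circuit is
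determined by its list, in which $u_{2j-1}$ and $u_{2j}$ are the places of
$e_{j-1}$ and $e_j$ in $\sigma_j$.

It helps to have a formula for the sign. Choose one cell for each relator.
If the edge of this cell at the place $u$ is $gf_a$, let
$\xi(u)\in(\Z G)^n$ be the row with $\pm g$ in column $a$ and zeros
elsewhere, the sign being that of the letter at $u$. Let $*$ transpose a
matrix and invert its group elements, and let $\tau$ extract the coefficient
of the identity. Define
\[
\omega(\mathbf u)=\tau\tr\bigl(\xi(u_1)^*\xi(u_2)\,\xi(u_3)^*\xi(u_4)
\cdots\xi(u_{2s-1})^*\xi(u_{2s})\bigr).
\]
This is the sign of the circuit if $\mathbf u$ is the list of a circuit, and
is $0$ otherwise. Thus
\begin{equation}\label{sumlists}
\Tr B^k=\sum_{\mathbf u\text{ of length }2k}\omega(\mathbf u).
\end{equation}

If $u,u'$ are close, the nonzero entry of $\xi(u)^*\xi(u')$ is represented,
up to sign, by a word of length at most $R+1$, read along the short arc
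between them. Using these words, the sum of $\xi(u)^*\xi(u')$ over the close
pairs in $r_i$ lifts to a matrix over $\Z F$, which is the matrix of
$B^R_{r_i}$. Since $k(R+1)<\ell/4$, a product of at most $k$ such words is
trivial in $G$ only if it is trivial in $F$. Hence, for $s\le k$,
\begin{equation}\label{local}
\sum_{\substack{u_{2t-1},\,u_{2t}\text{ close, in }r_{i_t}\\ 1\le t\le s}}
\omega(u_1,\dots,u_{2s})=\Tr\bigl(B^R_{r_{i_1}}\cdots B^R_{r_{i_s}}\bigr),
\end{equation}
where the trace on the right is taken on the tree.

Call a set of lists of length $2k$ \emph{negligible} if it has
$O(\ell^{k-1}R^{2k})$ elements. By choosing one place in each class first,
we obtain:

\begin{observation}\label{negl}
The lists whose $2k$ entries can be divided into fewer than $k$ classes,
each connected under the relation of closeness, form a negligible set.
\end{observation}

\subsection{Lists modelled on trees}
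A \emph{contour} $\pi$ is a closed walk $v_0,v_1,\dots,v_{2k}=v_0$ on a tree
with $k$ edges which traverses each edge once in each direction, taken up to
isomorphism. The vertex $v_0$ is the root. Vertices of even index are
\emph{white}, and those of odd index are \emph{black}. A contour is
determined by the way it pairs its $2k$ steps.

Given a list $\mathbf u$ of length $2k$, attach $u_h$ to the $h$-th step of
$\pi$. Each edge $\eta$ of the tree then carries two places: $u_\eta^-$ for
the step from white to black, and $u_\eta^+$ for the step from black to
white. Let $v$ be a white vertex, and let $\eta_1,\dots,\eta_s$ be its
edges, in the order in which the walk leaves $v$ along them. The \emph{local
list} at $v$ is
\[
\mathbf u_v=(u^-_{\eta_1},u^+_{\eta_1},\dots,u^-_{\eta_s},u^+_{\eta_s}).
\]
Let $\Omega_\pi$ be the set of lists such that:
\begin{itemize}
\item[(a)] all places carried by the edges at any one black vertex lie in
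the same relator;
\item[(b)] $u^-_\eta$ and $u^+_\eta$ are close, for every edge $\eta$;
\item[(c)] $\omega(\mathbf u_v)\ne0$, for every white vertex $v$.
\end{itemize}

\begin{lemma}\label{factor}
If $\mathbf u\in\Omega_\pi$, then
$\omega(\mathbf u)=\prod_{v\text{ white}}\omega(\mathbf u_v)$.
\end{lemma}

\begin{proof}
We use induction on the number of white vertices. If the root is the only
one, its local list is $\mathbf u$. Otherwise let $v$ be a white vertex as
far as possible from the root. Its edge $\eta_s$ points towards the root,
and its other edges end in leaves. So $\mathbf u$ contains the consecutive
block
\[
u^+_{\eta_s},\ u^-_{\eta_1},u^+_{\eta_1},\ \dots,\
u^-_{\eta_{s-1}},u^+_{\eta_{s-1}},\ u^-_{\eta_s}.
\]
In the product defining $\omega(\mathbf u)$, this block contributes the
$1\times1$ matrix
\[
\xi(u^+_{\eta_s})\Bigl(\prod_{t<s}\xi(u^-_{\eta_t})^*\xi(u^+_{\eta_t})\Bigr)
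\xi(u^-_{\eta_s})^*,
\]
whose entry is $0$ or lies in $\pm G$. By cyclic invariance of the trace,
the coefficient of the identity in this entry is $\omega(\mathbf u_v)$,
which is nonzero. The entry is therefore the scalar $\omega(\mathbf u_v)$,
and can be taken out of the product. What remains is a list satisfying
(a)--(c) for the contour with $v$ and its leaves removed.
\end{proof}

\subsection{Circuits are modelled on trees}

\begin{lemma}\label{trees}
Apart from a negligible set, every list of a circuit of length $k$ belongs
to some $\Omega_\pi$.
\end{lemma}

\begin{proof}
Let $U$ be the union of the cells of the circuit. It is connected, and we
claim that it is simply connected. If not, take a shortest edge loop in $U$
which is essential in $U$. By Greendlinger's lemma it contains more than
half of the boundary of a cell $\sigma$, hence more than $\ell/4$ edges of
$\sigma$. A cell which does not belong to the circuit shares at most
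$kL<\ell/4$ edges with $U$. So $\sigma$ belongs to the circuit, and we can
shorten the loop by pushing it across $\sigma$. This proves the claim.

Let $S$ be the union of the closed edges $e_j$ and of all intersections of
two distinct cells of the circuit. It has at most $k^2L<\ell/4$ edges, so it
is a forest. Each cell $\sigma$ of the circuit meets $S$ in at most
$(k-1)L+k\le R$ edges, so $\sigma\cap S$ is a disjoint union of arcs, some
of which may be points. Form a bipartite graph $\mathcal T$ with a black
vertex for each distinct cell, a white vertex for each component of $S$, and
an edge for each component of each $\sigma\cap S$. Distinct cells meet only
inside $S$. Thus $U$ is assembled from discs and trees, glued along
contractible sets in the pattern of $\mathcal T$, and is homotopy equivalent
to $\mathcal T$. Hence $\mathcal T$ is a tree.

The circuit defines a closed walk of length $2k$ on $\mathcal T$. It goes
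from the component of $S$ containing $e_0$ to $\sigma_1$, then to the
component containing $e_1$, and so on. Two steps along the same edge of
$\mathcal T$ have close places. Since $\mathcal T$ is a tree, each edge used
by the walk is used at least twice. If fewer than $k$ edges are used,
Observation \ref{negl} applies.

Otherwise the walk is a contour $\pi$, and (a) and (b) hold. Let $v$ be a
white vertex with edges $\eta_1,\dots,\eta_s$, and read the walk cyclically.
Let $e^{(t)}$ be the edge of the circuit at which the walk leaves $v$ along
$\eta_t$, and let $\sigma^{(t)}$ be the black end of $\eta_t$. The walk next
returns to $v$ along $\eta_t$, and does so at the edge $e^{(t+1)}$, with
indices modulo $s$. Thus $e^{(t)}$ and $e^{(t+1)}$ both lie in
$\sigma^{(t)}$. So
$(e^{(1)},\sigma^{(1)},e^{(2)},\dots,\sigma^{(s)},e^{(1)})$ is a circuit,
and its list is $\mathbf u_v$. This is (c).
\end{proof}

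Two different contours pair the steps differently, and the two pairings
together generate an equivalence relation with fewer than $k$ classes. So
$\Omega_\pi\cap\Omega_{\pi'}$ is negligible for $\pi\ne\pi'$, by (b) and
Observation \ref{negl}. Since $|\omega|\le1$, we may replace the right side
of \eqref{sumlists} by $\sum_\pi\sum_{\Omega_\pi}\omega$, with an error
$O(\ell^{k-1}R^{2k})$. Once a relator has been assigned to each black
vertex, the local lists at different white vertices vary independently.
Lemma \ref{factor} and \eqref{local} now give:

\begin{theorem}\label{count}
Under the assumptions \eqref{hyp},
\[
\Tr B^k=\sum_\pi\sum_\iota\prod_{v\text{ white}}
\Tr\bigl(B^R_{r_{\iota(y_1)}}\cdots B^R_{r_{\iota(y_s)}}\bigr)
+O(\ell^{k-1}R^{2k}).
\]
Here $\pi$ runs over the contours of length $2k$, and $\iota$ over the maps
from the black vertices of $\pi$ to $\{1,\dots,m\}$. The vertices
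$y_1,\dots,y_s$ are the neighbours of $v$, in the order in which the walk
leaves $v$ for them.
\end{theorem}

\section{Limiting distribution of the spectrum}\label{limit}

The Marchenko--Pastur law \cite{MP} with parameter $\lambda>0$ is the
probability measure
\[
\mu_\lambda=\max(1-\lambda,0)\,\delta_0+
\frac{\sqrt{4\lambda-(x-1-\lambda)^2}}{2\pi x}\,dx,
\]
where the density is supported on
$[(1-\sqrt\lambda)^2,(1+\sqrt\lambda)^2]$. For $k\ge1$ its moments are
\begin{equation}\label{moments}
\int x^k\,d\mu_\lambda
=\sum_{b=1}^k\frac1k\binom kb\binom k{b-1}\lambda^b
=\sum_\pi\lambda^{b(\pi)},
\end{equation}
where $b(\pi)$ is the number of black vertices of the contour $\pi$. See
\cite[Section 3.1]{BS} for the count of contours and \cite[Lecture 12]{NS}
for this normalization.

\begin{theorem}\label{MP}
Let $G$ be a random group with $n\ge2$ generators and $m\ge1$ relators, and
put $\lambda=m/(n-1)$. As $\ell\to\infty$, every moment of the spectral
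measure $\nu$ of $B/\ell$ converges in probability to the corresponding
moment of
\[
\nu_\infty=\delta_0+(n-1)\mu_\lambda .
\]
\end{theorem}

\begin{proof}
Both measures have mass $n$. Fix $k\ge1$ and put
$L=\lceil3\log_q\ell\rceil$. By Lemma \ref{pieces}, the assumptions
\eqref{hyp} hold a.a.s. Since $R=2kL=O(\log\ell)$, the error term in Theorem
\ref{count} is $o(\ell^k)$. By Theorem \ref{covthm} and Lemma \ref{proj},
\[
\ell^{-s}\Tr\bigl(B^R_{r_{i_1}}\cdots B^R_{r_{i_s}}\bigr)\longrightarrow
\frac{\Tr P^s}{(n-1)^s}=(n-1)^{1-s}
\]
in probability, whether or not the indices are distinct. A contour with $b$
black vertices has $k+1-b$ white vertices, whose degrees add up to $k$. Its
contribution to $\ell^{-k}\Tr B^k$ therefore tends to
\[
m^b(n-1)^{(k+1-b)-k}=(n-1)\lambda^b .
\]
Now sum over the contours and use \eqref{moments}.
\end{proof}

\section{Applications to groups}\label{appl}

Convergence of moments bounds the atom of $\nu$ at zero from above, and this
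is the direction which \eqref{rank} leaves open. We have
\[
\nu_\infty(\{0\})=1+\max(n-1-m,0)=n-\min(m,n-1).
\]
Let $K=(1+\sqrt\lambda)^2$ and $\varphi(x)=(1-x/K)^{2N}$. By dominated
convergence we can fix $N$ with
$\int\varphi\,d\nu_\infty<\nu_\infty(\{0\})+1/2$. The polynomial $\varphi$
is nonnegative and $\varphi(0)=1$. So Theorem \ref{MP} shows that a.a.s.
\[
n-\rho=\nu(\{0\})\le\int\varphi\,d\nu<n-\min(m,n-1)+\tfrac12 .
\]
Thus $\min(m,n-1)-\frac12<\rho\le\min(m,n-1)$. By Lemma \ref{pieces} and
Facts \ref{sc}, \ref{special} and \ref{atiyah}, the number $\rho$ is a.a.s.\
an integer. We have proved:

\begin{theorem}\label{betti}
For all $n\ge2$ and $m\ge1$, a random group $G$ with $n$ generators and $m$
relators a.a.s.\ satisfies
\[
b_1^{(2)}(G)=\max(n-1-m,0),\qquad b_2^{(2)}(G)=\max(m-n+1,0).
\]
\end{theorem}

To draw the consequences we need three more known results and a standard
observation.

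\begin{fact}[Kochloukova \cite{Koch}, with Bieri \cite{Bieri}]\label{koch}
Suppose $H$ has a finite two-dimensional classifying space of Euler
characteristic zero. Then a finitely generated kernel of an epimorphism
$H\to\Z$ is free.
\end{fact}

\begin{fact}[Kielak and Linton \cite{KL}]\label{kl}
A hyperbolic, virtually compact special group of cohomological dimension at
most two with $b_2^{(2)}=0$ is virtually free-by-cyclic. The free kernel may
have infinite rank.
\end{fact}

\begin{fact}[Feighn and Handel \cite{FH}]\label{fh}
Free-by-cyclic groups are coherent, whatever the rank of the kernel. Hence
so are virtually free-by-cyclic groups.
\end{fact}

\begin{observation}\label{euler}
Suppose $H$ has a finite two-dimensional classifying space and
$\chi(H)\ne0$. Then the kernel of an epimorphism $H\to\Z$ is not finitely
presented.
\end{observation}

Indeed, the kernel has cohomological dimension at most two. If it were
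finitely presented, its rational homology would be finite-dimensional, and
the Wang sequence would give $\chi(H)=0$.

\begin{theorem}\label{main}
Let $G$ be a random group with $n\ge2$ generators and $m\ge1$ relators. The
following hold a.a.s.
\begin{itemize}
\item[(a)] If $m\le n-2$, then $G$ is coherent and does not virtually fiber.
\item[(b)] If $m=n-1$, then $G$ has a subgroup of finite index of the form
$F_k\rtimes\Z$, with $F_k$ free of finite rank. In particular $G$ is
coherent.
\item[(c)] If $m\ge n$, then a subgroup of finite index in $G$ maps onto
$\Z$ with a kernel which is finitely generated but not finitely presented.
In particular $G$ is incoherent.
\end{itemize}
\end{theorem}

\begin{proof}
By Theorem \ref{betti} and Facts \ref{special} and \ref{kielak}, the group
$G$ virtually fibers exactly when $m\ge n-1$. Part (a) follows from this and
Facts \ref{kl} and \ref{fh}. For $m\ge n-1$, let $H$ be a subgroup of finite
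index which fibers. A finite cover of $X$ is a classifying space for $H$,
and $\chi(H)=[G:H](1-n+m)$. So (b) follows from Facts \ref{koch} and
\ref{fh}, and (c) from Observation \ref{euler}.
\end{proof}

\begin{remark}\label{two}
The range $m\le n-2$ is that of \cite{KKW}, and is included for
completeness. When $n=2$, Theorem \ref{betti} needs no spectral theory,
because $\rho$ is a positive integer and $\rho\le1$. The new cases are
$n\ge3$, $m\ge n-1$. The passage to finite index cannot be omitted. For
$n=2$ and $m=1$, the probability that $G$ itself fibers stays away from $1$
\cite{DT}. For $m\ge n$, the abelianization of $G$ is a.a.s.\ finite.
\end{remark}

\section{An extension to positive density}\label{dens}

In Gromov's model at density $d$ we take $m=\lfloor q^{d\ell}\rfloor$
independent uniform cyclically reduced relators of length $\ell$. Theorem
\ref{count} is no longer available. With so many relators, however, the
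second moment is enough.

\begin{fact}\label{oll}
Let $0<d<1/2$ and $\varepsilon>0$. Then a.a.s.\ $G$ is infinite,
torsion-free and hyperbolic, and $X$ is aspherical (Gromov; see
\cite{Oll05}). Moreover, every reduced van Kampen diagram with $c$ faces has
perimeter at least $(1-2d-\varepsilon)\ell c$ (Ollivier \cite{Oll07}). If
$d<1/6$, then a.a.s.\ $G$ acts freely and cocompactly on a CAT(0) cube
complex (Ollivier and Wise \cite{OW}).
\end{fact}

The next lemma is also known (see \cite{OW}), and has a short proof.

\begin{lemma}\label{conn}
If $0<d<1/4$, then a.a.s.\ cells are embedded, and two distinct cells are
disjoint or meet in one arc, possibly a vertex.
\end{lemma}

\begin{proof}
By Fact \ref{oll}, a reduced diagram with at least two faces has perimeter
greater than $\ell$. So a nontrivial cyclically reduced loop of length at
most $\ell$ is the boundary of a cell, and has length exactly $\ell$. In
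particular cells are embedded. By Lemma \ref{pieces}, distinct cells share
no arc of length $\ell/2$ or more.

Let $x,y$ be vertices common to distinct cells $\sigma,\sigma'$, and let
$\alpha,\alpha'$ be shortest arcs from $x$ to $y$ in their boundaries. If
$\alpha\ne\alpha'$, these arcs form a loop whose cyclic reduction is
nontrivial and has length at most $\ell$. Both arcs then have length
$\ell/2$, and together they bound a cell. That cell must equal both $\sigma$
and $\sigma'$, which is absurd. So $\alpha=\alpha'$, and
$\sigma\cap\sigma'$ is connected.
\end{proof}

\begin{theorem}\label{density}
Let $G$ be a random group on $n\ge2$ generators at density $d$.
\begin{itemize}
\item[(a)] If $0<d<1/4$, then $b_1^{(2)}(G)\to0$ in probability.
\item[(b)] If $0<d<1/6$, then a.a.s.\ $b_1^{(2)}(G)=0$, and $G$ virtually
fibers and is incoherent.
\end{itemize}
\end{theorem}

\begin{proof}
Fix $M$. Define $B'$ on $\widetilde X$ in the same way as $B$, using only
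the cells which belong to $r_1,\dots,r_M$, and let $\nu'$ be its spectral
measure. Since $0\le B'\le B$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\rho\ge\nu'\bigl((0,\infty)\bigr)\ge\frac{(\Tr B')^2}{\Tr B'^2}.
\end{equation}
Cells are embedded, so $\Tr B'=M\ell$. Next,
$\Tr B'^2=\sum\langle z_\sigma,z_{\sigma'}\rangle^2$, where $\sigma$ runs
over one cell for each of the $M$ relators and $\sigma'$ over all cells of
those relators. For $\sigma'\ne\sigma$, Lemma \ref{conn} shows that
$|\langle z_\sigma,z_{\sigma'}\rangle|$ is the length of the arc
$\sigma\cap\sigma'$. Counting this length once for each edge of the arc, we
get
\[
\Tr B'^2=M\ell^2+\sum_{(u,u')}\operatorname{len}(u,u').
\]
The sum is over the ordered pairs of distinct places of $r_1,\dots,r_M$
which carry the same generator, up to sign, and $\operatorname{len}(u,u')$
is the length of the longest common subword which aligns $u$ with $u'$.

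This expression depends only on the words $r_1,\dots,r_M$. By Fact \ref{sc}
and the same argument, it a.a.s.\ equals $\Tr B^2$ for the group
$\langle x_1,\dots,x_n\mid r_1,\dots,r_M\rangle$. So Theorem \ref{MP} gives
$\ell^{-2}\Tr B'^2\to M+M^2/(n-1)$ in probability. By \eqref{rank} and
\eqref{cs}, for every $\varepsilon>0$ we have a.a.s.
\[
b_1^{(2)}(G)\le n-1-\frac{M(n-1)}{M+n-1}+\varepsilon
=\frac{(n-1)^2}{M+n-1}+\varepsilon .
\]
Since $M$ is arbitrary, (a) follows.

For $d<1/6$, Facts \ref{oll}, \ref{special} and \ref{atiyah} show that
$b_1^{(2)}(G)$ is a.a.s.\ an integer, and hence zero. Now $G$ virtually
fibers by Fact \ref{kielak}. Since $\chi(G)=1-n+m>0$, it is incoherent by
Observation \ref{euler}.
\end{proof}

\subsection{Some further comments}
The restriction $d<1/6$ enters only through Facts \ref{atiyah} and
\ref{kielak}. Part (b) therefore holds at any density below $1/4$ at which
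random groups are a.a.s.\ virtually compact special. Without some such
input, we do not obtain exact vanishing at densities $d\ge1/6$.

The proof of Theorem \ref{main} does not exhibit the subgroup which fibers.

\medskip\noindent
\textbf{Question.} For fixed $m\ge n$, how does the least index of a
fibering subgroup grow with $\ell$?

\subsection*{Acknowledgements}
Besides the transfer matrix and the role of gradients, which come from
\cite{Rivin}, the argument borrows the following ideas. The use of
$\ell^2$-homology and virtual specialness to study the coherence of random
groups is from \cite{KKW}. Bounding a kernel by the atom of a limiting
spectral measure is the easy half of L\"uck's approximation theorem
\cite{Luck}, and has been applied to random complexes by Linial and Peled
\cite{LiP}. The sum over contours is the classical moment method for sample
covariance matrices \cite{BS}.

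\end{document}
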